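\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\cs}{\ensuremath{C^{*}}}
\newcommand{\csr}{C^{*}_{r}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_{2}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\def\labelenumi{\textnormal{(\alph{enumi})}}

\begin{document}

\title[The Boundary Criterion for Simplicity]{The Boundary Criterion for
Simplicity of Reduced \cs-algebras Fails beyond \'Etale Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L55, 22D25, 22A22}
\keywords{Groupoid, reduced \cs-algebra, \cs-simplicity, Furstenberg
boundary, totally disconnected group}

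\begin{abstract}
A discrete group has a simple reduced \cs-algebra exactly when it acts
freely on its Furstenberg boundary, and this criterion underlies the
simplicity theory of \'etale groupoids. We show that both implications
are false for locally compact groups. We also show that uniqueness of
the trace and the stability group criterion for simplicity fail outside
the \'etale setting.
\end{abstract}

\maketitle

\section*{Introduction}

One of the oldest problems about a locally compact groupoid $\mathcal G$
is to decide when $\csr(\mathcal G)$ is simple. By the reduced version of
Renault's Equivalence Theorem, due to Sims and Williams
\cite[Theorem~13]{SW}, the answer depends only on the equivalence class
of $\mathcal G$. For \'etale groupoids, and so for groupoids equivalent
to them, boundary theory now gives very good answers. A discrete group is
\emph{\cs-simple}, meaning that its reduced algebra is simple, if and
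only if it acts freely on its Furstenberg boundary \cite{KK,BKKO}, if and
only if it has no confined amenable subgroup \cite{Ken}. These results
were extended to \'etale groupoids in \cite{KKLRU}. Recently Bray and
Kennedy \cite{BK} proved that a minimal action of a countable group on a
compact space has a simple reduced crossed product if and only if some
stability group is \cs-simple; see also \cite{HK} and, for groupoids,
\cite{Bol}.

Much less is known when the isotropy is not discrete. A transitive
groupoid is equivalent to any of its stability groups \cite{MRW}, so the
first case to understand is that of a locally compact group. Here de la
Harpe \cite{dlH} asked whether non-discrete \cs-simple groups exist.
Suzuki \cite{Suz1,Suz2} constructed many, and Raum \cite{Raum} showed that
they are all totally disconnected. Caprace, Le~Boudec and Matte~Bon
\cite{CLM} proved that freeness on the Furstenberg boundary is still
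equivalent to the absence of confined relatively amenable subgroups, and
Arimoto \cite{Ari} proved that for totally disconnected groups it makes
the reduced algebra of the boundary groupoid simple. The central question
has remained open: does freeness characterize \cs-simplicity? As far as
we know, neither implication had been decided.

We show that both are false. There is a compactly generated unimodular
group which acts freely on its Furstenberg boundary and is not \cs-simple
(Theorem~\ref{thm-free}). There is also a unimodular \cs-simple group
with a confined abelian subgroup; every point of every boundary of this
group has a nontrivial stabilizer (Theorem~\ref{thm-simple}).

The other main parts of the discrete theory fail as well. The reduced
algebra of any second countable totally disconnected group is a corner of
a quotient of the reduced algebra of a group with a free boundary action
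(Theorem~\ref{thm-universal}). In contrast with \cite{BKKO}, a \cs-simple
group can have a minimal action on a compact space whose reduced crossed
product is not simple (Corollary~\ref{cor-minimal}). It can also have a
von Neumann algebra that is not a factor, and an open normal subgroup
that is not \cs-simple. Finally, in contrast with \cite{BK}, there is a
minimal transformation groupoid over the Cantor set whose reduced algebra
is simple although none of its stability groups is \cs-simple
(Theorem~\ref{thm-trace}). We do not offer a replacement criterion, and
we do not know whether the group in Theorem~\ref{thm-simple} can be taken
compactly generated.

All the examples are limits of towers of groups. Towers of this kind, and
their combination with Powers's averaging argument \cite{Pow}, come from
Suzuki's papers. What is new is the control of the representations at
each stage. Section~\ref{sec-free} uses a discrete orbit in the dual of a
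wreath product; such orbits were used in \cite{BBLS} to produce primitive
ideals for discrete groups. Section~\ref{sec-simple} iterates Smith's box
product \cite{Smi}, a generalization of the Burger--Mozes groups.
Section~\ref{sec-trace} imitates Goodearl's inductive limits \cite{Goo},
in which a small proportion of the connecting maps forces simplicity.

Section~\ref{sec-back} fixes notation, and Section~\ref{sec-towers}
describes towers and their reduced algebras. The three remaining sections
are independent of one another. An appendix proves the form of Powers's
argument that we need. From now on, a \emph{group} is second countable,
totally disconnected, locally compact and Hausdorff. Representations are
unitary or nondegenerate, and ideals are closed and two-sided.

\section{Background}\label{sec-back}

We write $\lambda$ for the left regular representation of a group $G$,
and $L(G)$ for the von Neumann algebra it generates. Normalized Haar
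measure on a compact subgroup $K$ defines a projection
$p_{K}\in M(\csr(G))$, which lies in $\csr(G)$ if $K$ is open. If $\pi$ is
a representation, then $\pi^{K}$ denotes the space of $K$-fixed vectors,
regarded as a representation of the normalizer of $K$. If $K$ is normal,
then $p_{K}\csr(G)\cong\csr(G/K)$. If $H$ is an open subgroup, then
$\csr(H)\subset\csr(G)$.

A representation is \emph{tempered} if it factors through $\csr(G)$. This
property passes to subrepresentations and to restrictions to closed
subgroups. It is preserved by induction, by tensoring with a character,
and by lifting along a quotient map with amenable kernel
\cite[Appendices F and~G]{BHV}.

A \emph{boundary} of $G$ is a compact $G$-space $X$ such that the orbit
closure of every probability measure on $X$ contains every point mass.
The \emph{Furstenberg boundary} $\partial G$ is the boundary which maps
equivariantly onto all the others. A closed subgroup $H$ is
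\emph{relatively amenable} if it fixes a point in every nonempty compact
convex $G$-space. Equivalently, $H$ fixes a state on the algebra
$C_{u}(G)$ of bounded functions on which left translation is norm
continuous \cite{CM}. Given a compact set $C\subset G\setminus\{1\}$, we
say that $H$ is \emph{confined by $C$} if $H$ meets every conjugate of
$C$, and that $H$ is \emph{confined} if it is confined by some $C$. The
subgroups confined by $C$ form a closed, conjugation invariant subset of
the compact Chabauty space of closed subgroups.

\begin{thm}[\cite{CLM}]\label{thm-clm}
A group $G$ acts freely on $\partial G$ if and only if no relatively
amenable closed subgroup of $G$ is confined.
\end{thm}

For an edge $(u,x)$ of a tree $\T$, let $\T(u,x)$ be the set of vertices
which are closer to $x$ than to $u$. The next lemma is proved in
Appendix~\ref{sec-powers}.

\begin{lemma}\label{lem-powers}
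Suppose that a group $P$ acts on a tree with open vertex stabilizers, and
that $(u,x)$ is an edge with $U=P_{u}\cap P_{x}$ compact. Suppose that
$\tau\in P_{u}$ normalizes $U$ and that the vertices $\tau^{j}x$,
$j\in\Z$, are distinct.
\begin{enumerate}
\item The set $\Theta=\{g\in P:gx\in\T(u,x)\}$ satisfies
$U\Theta=\Theta$. Its translates $\tau^{j}\Theta$ are pairwise disjoint,
and $s(P\setminus\Theta)\subset\Theta$ for all $s\in P_{x}\setminus U$.
\item There is a faithful state $\omega$ on $p_{U}\csr(P_{x})p_{U}$ such
that, for every $y$ in this algebra,
$\frac1k\sum_{j=1}^{k}\tau^{j}y\tau^{-j}\to\omega(y)p_{U}$ in $\csr(P)$.
\end{enumerate}
\end{lemma}

We give amalgams and HNN extensions over open subgroups the topology in
which the vertex groups are open \cite[\S8.B]{CdH}. If $U$ is a compact
open subgroup of $S$, we put
\[
P(S,U)=S*_{U}(U\times\Z).
\]
This group is unimodular if $S$ is. Lemma~\ref{lem-powers} applies to its
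Bass--Serre tree, with $P_{x}=S$ and with $\tau$ the generator of $\Z$.

\section{Towers}\label{sec-towers}

\begin{definition}
A \emph{tower} is a sequence of groups $S_{n}$ and compact subgroups
$F_{n}\subset S_{n+1}$ with the following properties: $S_{n}$ is a closed
subgroup of $S_{n+1}$ which normalizes $F_{n}$ and meets it trivially, and
$F_{n}S_{n}\cong F_{n}\rtimes S_{n}$ is open in $S_{n+1}$.
\end{definition}

For $m\le n$, the set $S_{m,n}=F_{n-1}\cdots F_{m}S_{m}$ is an open
subgroup of $S_{n}$, and $S_{m,n+1}=F_{n}\rtimes S_{m,n}$ retracts onto
$S_{m,n}$ with compact kernel. Hence $G_{m}=\varprojlim_{n}S_{m,n}$ is a
group. It comes with a retraction $q_{m}:G_{m}\to S_{m}$ whose kernel
$K_{m}$ is compact, and $G_{m}=q_{m+1}^{-1}(F_{m}S_{m})$ is open in
$G_{m+1}$. The \emph{limit} of the tower is
\[
G=\bigcup_{m}G_{m},
\]
topologized so that each $G_{m}$ is open. We have $K_{m}=K_{m+1}F_{m}$,
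and every neighborhood of $1$ contains $K_{m}$ for large $m$. If every
$S_{n}$ is unimodular, then so is $G$.

We identify $\csr(S_{n})$ with $p_{K_{n}}\csr(G_{n})\subset\csr(G)$. These
subalgebras increase, the inclusions being $a\mapsto ap_{F_{n}}$. Their
union is dense, because $p_{K_{n}}\to1$ strictly. In particular, every
nonzero ideal of $\csr(G)$ has nonzero intersection with some
$\csr(S_{n})$. In the same way we identify $L^{2}(S_{n})$ with the space
of left $K_{n}$-invariant functions in $L^{2}(G_{n})$. These subspaces
increase, and their union is dense in $L^{2}(G)$.

\begin{lemma}\label{lem-tower}
Let $G$ be the limit of a tower.
\begin{enumerate}
\item Suppose that, for every $n$ and every tempered representation
$\rho$ of $S_{n+1}$, the representation $\rho^{F_{n}}$ of $\csr(S_{n})$
is zero or faithful. Then $G$ is \cs-simple.
\item Suppose that $\sigma_{n}$, $n\ge m$, are tempered representations
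of the $S_{n}$ such that $\sigma_{n+1}^{F_{n}}$ is a nonzero multiple of
$\sigma_{n}$. Then $\csr(G)$ has an ideal $I$ with
$I\cap\csr(S_{n})=\ker\sigma_{n}$ for all $n\ge m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\pi$ be a nonzero tempered representation of $G$. For large $n$,
the representation $\pi^{K_{n}}=(\pi^{K_{n+1}})^{F_{n}}$ is nonzero, and
so it is faithful on $\csr(S_{n})$. Thus $\pi$ is faithful.

(b) We have $\ker\sigma_{n+1}\cap\csr(S_{n})=\ker\sigma_{n}$. Let $I$ be
the closure of $\bigcup_{n}\ker\sigma_{n}$.
\end{proof}

A sequence of compact open subgroups $U_{n}\subset S_{n}$ is
\emph{shrinking} if every neighborhood of $1$ in $G$ contains
$L_{n}:=q_{n}^{-1}(U_{n})$ for all large $n$. We can arrange this even
when $S_{n+1}$ is built from $U_{n}$. Fix a decreasing basis
$(V_{m,j})_{j}$ of compact open subgroups of each $S_{m}$, and choose
$U_{n}$ inside the finitely many open subgroups
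$F_{n-1}\cdots F_{m}V_{m,n}$, $0\le m\le n$.

\begin{lemma}\label{lem-free}
Suppose that $(U_{n})$ is shrinking, and that for each $n$ there is a
continuous surjective homomorphism $S_{n+1}\to P(S_{n},U_{n})$ which is
trivial on $F_{n}$ and is the identity on $S_{n}$. Then $G$ acts freely
on $\partial G$.
\end{lemma}

\begin{proof}
Let $H$ be relatively amenable, and let $C\subset G\setminus\{1\}$ be
compact. Choose $n$ with $C\subset G_{n}\setminus L_{n}$. Take $\Theta$
and $\tau$ for $P(S_{n},U_{n})$ as in Lemma~\ref{lem-powers}. Let
$\Theta'$ be the inverse image of $\Theta$ in $G_{n+1}$, and let
$t\in G_{n+1}$ lift $\tau$. Put $\Xi=\bigcup_{y}\Theta'y$, where $y$ runs
over representatives of the right cosets of $G_{n+1}$ in $G$. Then
$L_{n}\Xi=\Xi$, so the characteristic function of $\Xi$ is in $C_{u}(G)$.
The sets $t^{j}\Xi$ are disjoint, and $c(G\setminus\Xi)\subset\Xi$ for
all $c\in C$.

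A state fixed by $H$ gives mass at most $1/3$ to one of $\Xi$, $t\Xi$ and
$t^{2}\Xi$. So some conjugate of $H$ fixes a state $m$ with
$m(\Xi)\le1/3$. No element of $C$ fixes $m$, so this conjugate misses
$C$. Now apply Theorem~\ref{thm-clm}.
\end{proof}

\section{Free boundary actions without simplicity}\label{sec-free}

\begin{thm}\label{thm-free}
There is a compactly generated unimodular group which acts freely on its
Furstenberg boundary and is not \cs-simple.
\end{thm}

\begin{proof}
For a countable group $\Gamma$, let $\langle a\rangle$ be infinite cyclic
and put
\[
\Gamma^{+}=N\rtimes(\Gamma*\langle a\rangle),\qquad
N=\bigoplus_{(\Gamma*\langle a\rangle)/\Gamma}\Z/2 .
\]
Let $b\in N$ generate the summand indexed by the coset $\Gamma$. Then $b$
commutes with $\Gamma$, and $\Gamma^{+}$ is generated by $\Gamma$, $a$
and $b$. An inclusion $\Gamma\subset\Lambda$ extends to an inclusion
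$\Gamma^{+}\subset\Lambda^{+}$ which matches the elements $a$ and $b$, and
the construction commutes with increasing unions.

For integers $m\le n$, define $\Gamma_{m,m}=1$ and
$\Gamma_{m,n+1}=\Gamma_{m,n}^{+}$, calling the new generators $a_{n}$ and
$b_{n}$. Then $\Gamma_{m,n}\subset\Gamma_{m-1,n}$, and the groups
$\Gamma_{n}=\bigcup_{m\le n}\Gamma_{m,n}$ satisfy
$\Gamma_{n+1}=\Gamma_{n}^{+}$ for all $n\in\Z$. They form a tower with
$F_{n}=\langle b_{n}\rangle$. In its limit $G$ we have
\[
K_{n}=\prod_{j\ge n}\langle b_{j}\rangle,\qquad
G_{n}=K_{n}\times\Gamma_{n}.
\]
The shift $a_{j}\mapsto a_{j+1}$, $b_{j}\mapsto b_{j+1}$ defines a
topological automorphism $\alpha$ of $G$ with $\alpha(K_{n})=K_{n+1}$.
The group $G$ is unimodular. It acts freely on $\partial G$ by
Lemma~\ref{lem-free}, applied with $U_{n}=1$.

We claim that $\csr(G)$ has a nonzero proper $\alpha$-invariant ideal. Put
\[
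r_{n}=(1+b_{n})(1+a_{n}b_{n}a_{n}^{-1})\in\csr(\Gamma_{n+1}).
\]
These elements are nonzero, and $\alpha(r_{n})=r_{n+1}$. Let $J$ be the
ideal they generate. If $J$ contained the projection $p_{K_{0}}$, then
for some $m\le0$ the ideal generated by $\{r_{n}:n\ge m\}$ would contain
$p_{K_{0}}$, and hence also the smaller projection $p_{K_{m}}$.

To exclude this, write $N_{n}$ for the base group of $\Gamma_{n}^{+}$. Let
$\chi_{n}$ be the character of $N_{n}$ which is $1$ on $b_{n}$ and $-1$ on
the generator of every other summand. It is fixed by $\Gamma_{n}$.
Starting with the regular representation $\sigma_{m}$ of $\Gamma_{m}$,
define tempered representations
\[
\sigma_{n+1}=\Ind_{N_{n}\rtimes\Gamma_{n}}^{\Gamma_{n+1}}
(\chi_{n}\otimes\sigma_{n}).
\]
The space of $\sigma_{n+1}$ is a direct sum over the cosets $y$ of
$\Gamma_{n}$ in $\Gamma_{n}*\langle a_{n}\rangle$. On the summand indexed
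by $y$, the generator of $N_{n}$ indexed by $y$ acts as $1$ and all the
others act as $-1$. Hence $\sigma_{n+1}^{F_{n}}=\sigma_{n}$ and
$\sigma_{n+1}(r_{n})=0$. Lemma~\ref{lem-tower}(b) now gives an ideal which
contains $r_{n}$ for all $n\ge m$, but does not contain the identity
$p_{K_{m}}$ of $\csr(\Gamma_{m})$. This proves the claim.

Let $O=G\times G$ and $G^{\sharp}=O\rtimes\langle\zeta\rangle$, where
$\zeta$ has infinite order and acts by $\alpha\times\alpha^{-1}$. This
automorphism preserves Haar measure, so $G^{\sharp}$ is unimodular. It is
generated by $\zeta$, the group $K_{0}\times K_{0}$, and the copies of
$a_{0}$ and $b_{0}$ in the two factors. The kernel of the map
\[
\csr(O)=\csr(G)\otimes\csr(G)\to(\csr(G)/J)\otimes(\csr(G)/J)
\]
of minimal tensor products is a nonzero proper $\zeta$-invariant ideal.
So $\csr(G^{\sharp})=\csr(O)\rtimes\Z$ is not simple.

It remains to show that no relatively amenable subgroup $H$ of
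$G^{\sharp}$ is confined. Suppose that $H$ is confined by $C$. Right coset
representatives give an $O$-equivariant unital embedding of $C_{u}(O)$ in
$C_{u}(G^{\sharp})$, so $H\cap O$ is relatively amenable in $O$. The group
$O$ acts freely on its boundary $\partial G\times\partial G$, so by
Theorem~\ref{thm-clm} a sequence of $O$-conjugates of $H\cap O$ tends to
the trivial group. Let $H'$ be a cluster point of the corresponding
conjugates of $H$. Then $H'$ is confined by $C$, and $H'\cap O=1$ because
$O$ is open. So $H'=\langle\gamma\rangle$ with $\gamma\notin O$.

Since $C$ meets only finitely many cosets of $O$, there is a $d$ such that
every conjugate of $\gamma$ has a power in $C$ with exponent between $-d$
and $d$. Thus $\gamma^{d!}$ and its inverse have relatively compact
conjugacy classes. One of the two has the form $(h,h')\zeta^{k}$ with
$k>0$. Its commutators with the elements $(a_{l},1)$ are
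\[
(a_{l}\,h\,a_{l+k}^{-1}\,h^{-1},\,1),
\]
and they must all lie in a single $G_{n}\times G_{n}$. But for large $l$
we have $a_{l},h\in G_{l+k}$ and $a_{l+k}\notin G_{l+k}$. This is a
contradiction.
\end{proof}

If we drop compact generation, freeness does not restrict the corners of
quotients of $\csr(G)$ that come from groups.

\begin{thm}\label{thm-universal}
For every group $H$ there is a group $G$, acting freely on $\partial G$,
such that $L(H)$ is isomorphic to a corner of $L(G)$ and $\csr(H)$ is
isomorphic to a corner of a proper quotient of $\csr(G)$. Moreover $L(G)$
is not a factor. When $H$ is trivial, $G$ is unimodular and has a
square-integrable irreducible representation.
\end{thm}

\begin{proof}
Let $S_{0}=H$ and $k_{n}=2^{n+1}$. Choosing the $U_{n}$ to be shrinking,
put
\[
P_{n}=P(S_{n},U_{n}),\qquad N_{n}=\prod_{P_{n}/S_{n}}\Sym(k_{n}),\qquad
S_{n+1}=N_{n}\rtimes P_{n}.
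\]
Let $F_{n}$ consist of the elements of $N_{n}$ whose coordinate at the
coset $S_{n}$ lies in $\Sym(k_{n}-1)$. The limit $G$ acts freely on
$\partial G$ by Lemma~\ref{lem-free}.

The representation $\ell^{2}(N_{n}/F_{n})$ is the sum of the trivial
representation and the standard irreducible representation of the
coordinate at $S_{n}$. Hence $\varepsilon_{n}=p_{F_{n}}-p_{N_{n}}$ is a
minimal projection of $\cs(N_{n})$, and it commutes with $S_{n}$.
Conjugation by $g\in P_{n}\setminus S_{n}$ moves $\varepsilon_{n}$ into a
block of $\cs(N_{n})$ which $p_{F_{n}}$ annihilates. So for
$\nu\in N_{n}$ and $g\in P_{n}$, the product
$p_{F_{n}}\nu g\varepsilon_{n}$ is zero if $g\notin S_{n}$, and is a
scalar multiple of $g\varepsilon_{n}$ otherwise. Integrating gives
\begin{equation}\label{eq-pin}
p_{F_{n}}\lambda(C_{c}(S_{n+1}))\varepsilon_{n}\subset
\lambda(C_{c}(S_{n}))\varepsilon_{n}.
\end{equation}

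The projections
$f_{n}=\varepsilon_{0}\cdots\varepsilon_{n-1}p_{K_{n}}\in L(G)$ decrease,
commute with $H$, and start at $f_{0}=p_{K_{0}}$. By \eqref{eq-pin} and
induction,
$p_{K_{0}}\lambda(C_{c}(G_{n}))f_{n}\subset\lambda(C_{c}(H))f_{n}$. Their
limit $f$ therefore satisfies
\[
p_{K_{0}}\lambda(C_{c}(G))f=\lambda(C_{c}(H))f.
\]
In particular, the central support $z$ of $f$ satisfies $zp_{K_{0}}=f$.

For $\xi\in L^{2}(S_{n})$ we have
$\|\varepsilon_{n}\xi\|^{2}=(1-1/k_{n})\|\xi\|^{2}$. So
$\|f\xi\|^{2}=c\|\xi\|^{2}$ on $L^{2}(H)$, where
$c=\prod_{n}(1-1/k_{n})>0$. Multiplication by $f$ is thus injective on
$L(H)$. It follows that $fL(G)f\cong L(H)$, and that $\csr(H)$ is the
corner of $z\csr(G)$ determined by $p_{K_{0}}$. Finally, $z$ annihilates
the nonzero multiplier $p_{K_{0}}-f_{1}$ of $\csr(G)$. So the quotient is
proper, and $z\ne0,1$. If $H$ is trivial, then $f$ is a minimal projection
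of $L(G)$.
\end{proof}

\section{Simplicity without a free boundary action}\label{sec-simple}

Let $C$ be a compact subset of $S\setminus\{1\}$. We call a subgroup of
$S$ \emph{good} if it is compact, has exponent two, and is confined by
$C$. Good subgroups are abelian. We say that $(S,C)$ is \emph{covered} if
every nonzero tempered representation of $S$ has a nonzero vector fixed
by a good subgroup. For example, $((\Z/2)^{2},(\Z/2)^{2}\setminus\{1\})$
is covered, because every character of $(\Z/2)^{2}$ has a nontrivial
kernel.

Fix a covered pair $(S,C)$. We will construct a covered pair $(S',C')$
such that $S\subset S'$ is one step of a tower as in
Lemma~\ref{lem-tower}(a).

Call a compact open subgroup of $S$ \emph{large} if it contains a good
subgroup. A good subgroup lies in some compact open subgroup, and the
irreducible representations of the latter have open kernels. So every
nonzero tempered representation has a nonzero vector fixed by a large
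subgroup. In other words,
\begin{equation}\label{eq-large}
\text{the $p_{H}$, with $H$ large, generate $\csr(S)$ as an ideal.}
\end{equation}
Let $\Omega$ be the countable $S$-set $\bigsqcup_{H}S/H$, where $H$ runs
over the large subgroups. The kernel $K$ of this action is a compact
normal subgroup with $p_{H}\le p_{K}$ for all large $H$. So $p_{K}=1$ by
\eqref{eq-large}, and $K$ is trivial. Since the stabilizers are compact
and open, $S$ is a closed subgroup of $\Sym(\Omega)$.

Let $\T$ be the bipartite tree in which the \emph{big} vertices have
valence $|\Omega|$ and the \emph{small} vertices have countably infinite
valence. Color the small vertices by $\Omega$ and the big vertices by
$\Z$, so that the coloring $c$ is a bijection from the neighbors of each
big vertex onto $\Omega$, and from the neighbors of each small vertex onto
$\Z$. Through $c$, a type-preserving automorphism $g$ has a \emph{local
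action} $\ell(g,v)$ at each vertex $v$, which is a permutation of $\Omega$
or of $\Z$. Let $S'$ be the group of those $g$ whose local actions lie in
$S$ at the big vertices and are translations at the small ones. We give
$S'$ the topology of pointwise convergence. This is the box product of
\cite{Smi}.

A \emph{branch} at a vertex $x$ is a component of $\T\setminus\{x\}$.
Membership of $S'$ is a local condition, so elements of $S'$ can be glued
together along branches.

\begin{lemma}\label{lem-box}
The group $S'$ is locally compact, has compact open edge stabilizers, and
is unimodular if $S$ is. Every small vertex is fixed by an element whose
local action there is translation by $1$. For every big vertex $x$ there
is a continuous homomorphism $s\mapsto s^{x}$ from $S$ to $S'_{x}$ such
that $\ell(s^{x},x)=s$, and such that $s^{x}$ is trivial on every branch
at $x$ which it preserves.
\end{lemma}

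\begin{proof}
The group $S'$ is closed in the symmetric group of the vertex set. Point
stabilizers in $S$ and in $\Z$ have finite orbits. By induction on the
distance, an edge stabilizer has finite orbits on the vertices, and so it
is compact.

Two colorings which agree at a vertex differ by a unique automorphism
fixing that vertex. Apply this to $c$ and to the coloring obtained by
shifting the colors in $\Z$, or by permuting the colors in $\Omega$ by an
element of $S$. We find that $S'_{u}\to\Z$ and $S'_{x}\to S$ are
surjective for small $u$ and big $x$.

Identify the neighbors of $x$ with $\Omega$. In each $S$-orbit choose a
point $u_{0}$, and for each $u$ in that orbit choose
$\theta_{u}\in S'_{x}$ with $\theta_{u}u_{0}=u$. Let $s^{x}$ fix $x$ and
agree with $\theta_{su}\theta_{u}^{-1}$ on the branch containing $u$. This
has the required properties.

The vertex stabilizers are open, and are extensions of $S$ or $\Z$ by
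compact groups. They generate $S'$, because together they act transitively
on the big vertices. This gives the assertion about unimodularity.
\end{proof}

Fix a big vertex $x_{0}$, identify $S$ with $S^{x_{0}}$, and let $F$ be the
compact group fixing $x_{0}$ and all its neighbors. Then
$S'_{x_{0}}=F\rtimes S$. Put $C'=FC$.

\begin{prop}\label{prop-faithful}
If $\rho$ is a tempered representation of $S'$ and $\rho^{F}\ne0$, then
$\rho^{F}$ is faithful on $\csr(S)$.
\end{prop}

\begin{proof}
Let $I=\ker\rho^{F}$, and let $H$ be large. Then $FH$ is the stabilizer of
an edge $(u,x_{0})$. It is also the kernel of $S'_{u}\to\Z$, so it is
normal in $S'_{u}$. Hence Lemma~\ref{lem-powers}(b) applies to this edge.
It shows that $p_{H}\in I$ whenever $p_{H}Ip_{H}\neq0$.

Suppose that $I\ne0$. By \eqref{eq-large} there is a large $H$ with
$p_{H}Ip_{H}\ne0$, so $p_{H}\in I$. If $H_{1}$ is any large subgroup, then
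$p_{H_{1}}p_{H}p_{H_{1}}$ is a nonzero element of $p_{H_{1}}Ip_{H_{1}}$,
so $p_{H_{1}}\in I$ too. Now \eqref{eq-large} gives $I=\csr(S)$, which
contradicts $\rho^{F}\neq0$.
\end{proof}

It remains to show that $(S',C')$ is covered. Call a subgroup $D$ of $S'$
\emph{full at} a big vertex $x$ if $\{\ell(g,x):g\in D,\ gx=x\}$ meets
every conjugate of $C$ in $S$. For $g\in S'$ and $s=\ell(g,x_{0})$ we have
\[
gC'g^{-1}=\{h\in S'_{gx_{0}}:\ell(h,gx_{0})\in sCs^{-1}\}.
\]
So a closed subgroup which is full at every big vertex is confined by
$C'$.

For an edge $(u,x)$ with $u$ small, let $R(u,x)$ be the compact group of
elements of $S'$ which fix every vertex outside $\T(u,x)$. A closed
subgroup of $R(u,x)$ is \emph{admissible} if it has exponent two and is
full at every big vertex of $\T(u,x)$.

We need the following \emph{diagonal construction} at a big vertex $x$.
Call an edge $(u,y)$ \emph{outer} for $x$ if $u$ is adjacent to $x$ and
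$y\ne x$. Suppose that for each outer edge we have a closed subgroup
$D(u,y)\subset R(u,y)$ of exponent two, and that conjugation by $S^{x}$
permutes these groups in the same way as it permutes the edges. The
stabilizer of $u$ in $S^{x}$ is trivial on the branch containing $u$. So
the $D(u,y)$ may be prescribed freely for one $u$ in each orbit. Let $B$
be the centralizer of $S^{x}$ in $\prod D(u,y)$. It is compact of exponent
two. It projects onto each factor, since an element of one factor can be
copied to all the branches in its orbit. Thus $B$ is full at a vertex of
$\T(u,y)$ whenever $D(u,y)$ is.

\begin{lemma}\label{lem-admissible}
Every $R(u,x)$ has an admissible subgroup.
\end{lemma}

\begin{proof}
We show by induction on $k$ that every $R(u,x)$ has a closed subgroup of
exponent two which is full at the big vertices of $\T(u,x)$ at distance
less than $2k$ from $x$. For $k=0$, take the trivial group.

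Given the assertion for $k$, perform the diagonal construction at $x$ with
groups which it provides. Let $B'$ be obtained from $B$ by deleting the
coordinates in the branch containing $u$. Choose a good subgroup $D$ of
the large group $S_{c(u)}$. Then $D^{x}$ lies in $R(u,x)$ and commutes
with $B'$, and $D^{x}B'$ proves the assertion for $k+1$.

Having exponent two and being full at a given vertex are closed conditions
in the Chabauty space of the compact group $R(u,x)$. So any cluster point
of the groups just constructed is admissible.
\end{proof}

\begin{prop}\label{prop-covered}
The pair $(S',C')$ is covered.
\end{prop}

\begin{proof}
Suppose that $\rho$ is a nonzero tempered representation of $S'$ in which
no good subgroup fixes a nonzero vector.

Fix a small vertex $u$, and choose an admissible $D(u,x)$ for each
neighbor $x$ of $u$. The restriction of $\rho$ to the compact abelian
group $\prod_{x}D(u,x)$ is a sum of characters $\psi=(\psi_{x})$ with
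values in $\{\pm1\}$. Suppose that none of the $\psi_{x}$ is nontrivial,
or that at least two are. Then $\ker\psi$ projects onto every factor, so
it is full at every big vertex and hence good. This is excluded, so
exactly one $\psi_{x}$ is nontrivial. Therefore the projections
$e(u,x)=1-\rho(p_{D(u,x)})$ are pairwise orthogonal, and
\begin{equation}\label{eq-one}
e(u,x)=1-\sum_{y\neq x}e(u,y),
\end{equation}
where $y$ runs over the other neighbors of $u$. This holds for all choices
of the admissible subgroups. The right-hand side does not involve
$D(u,x)$, so $e(u,x)$ does not depend on that choice. Equation
\eqref{eq-one} also shows that $e(u,x)$ commutes with $\rho(R(u,x))$.

Choose a nonzero vector $v$ which is fixed by the pointwise stabilizer of
a finite subtree $\mathcal S$, and a small vertex $u_{0}$. We may assume
that $u_{0}\in\mathcal S$. Consider the edges $(u,x)$, with $u$ small,
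which point away from $u_{0}$. If $x\notin\mathcal S$, then $R(u,x)$ fixes
$v$, and so $e(u,x)v=0$. On the other hand $\sum_{x}e(u_{0},x)v=v$. So
among these edges we can choose one with $v':=e(u,x)v\ne0$ and with $x$ as
far from $u_{0}$ as possible.

We claim that $e(u',y)v'=0$ for every edge $(u',y)$ which is outer for
$x$. If $u'=u$, this follows from orthogonality. If $u'\neq u$, then
$(u',y)$ points away from $u_{0}$, and $e(u',y)v=0$ by the choice of $x$.
Moreover $R(u',y)\subset R(u,x)$, so $e(u',y)$ commutes with $e(u,x)$.
This proves the claim.

Thus $v'$ is fixed by every admissible subgroup attached to an outer edge
for $x$. Perform the diagonal construction at $x$ with admissible
subgroups. The resulting group $B$ fixes $v'$, commutes with $S^{x}$, and
is full at every big vertex other than $x$. So $\rho^{B}$ is a nonzero
tempered representation of the closed subgroup $S^{x}\cong S$. Since
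$(S,C)$ is covered, there is a good subgroup $D\subset S$ such that
$D^{x}$ fixes a nonzero vector in $\rho^{B}$. The group $D^{x}B$ is
compact, has exponent two, and is full at every big vertex. So it is a
good subgroup of $S'$ which fixes a nonzero vector. This is a
contradiction.
\end{proof}

\begin{thm}\label{thm-simple}
There is a unimodular \cs-simple group $G$ which has a confined abelian
closed subgroup. There is a compact set $C\subset G\setminus\{1\}$ such
that every point of every boundary of $G$ is fixed by some element of $C$.
\end{thm}

\begin{proof}
Start with $S_{0}=(\Z/2)^{2}$ and $C_{0}=S_{0}\setminus\{1\}$. By
Proposition~\ref{prop-covered} we may define
$(S_{n+1},C_{n+1})=(S_{n}',C_{n}')$ for all $n$. The limit $G$ of this
tower is unimodular. It is \cs-simple by Proposition~\ref{prop-faithful}
and Lemma~\ref{lem-tower}(a).

Since $C_{n+1}=F_{n}C_{n}$, the compact set
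$C=q_{n}^{-1}(C_{n})\subset G\setminus\{1\}$ does not depend on $n$. Choose
a good subgroup $D_{n}\subset S_{n}$, and let $H$ be a Chabauty cluster
point of the groups $H_{n}=q_{n}^{-1}(D_{n})$. The group $H_{n}$ meets
$gCg^{-1}$ for all $g\in G_{n}$, so $H$ is confined by $C$. The square of
each element of $H_{n}$ lies in $K_{n}$. So $H$ has exponent two, and is
abelian.

Let $X$ be a boundary and let $x\in X$. The group $H$ fixes a probability
measure $m$ on $X$, and there is a net with $g_{i}m\to\delta_{x}$. Each
$g_{i}m$ is fixed by some $c_{i}\in C\cap g_{i}Hg_{i}^{-1}$. Any cluster
point of $(c_{i})$ lies in $C$ and fixes $x$.
\end{proof}

\begin{cor}\label{cor-minimal}
The \cs-simple group $G$ of Theorem~\ref{thm-simple} acts minimally on a
compact metrizable space $X$ for which $C(X)\rtimes_{r}G$ is not simple.
\end{cor}

\begin{proof}
Let $X$ be a minimal subset of the closure of the conjugacy class of the
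confined abelian subgroup. Fix $H\in X$; it is abelian and nontrivial.
Choose $c\in H\setminus\{1\}$ and a compact open subgroup $L$ with
$c\notin L$. Then $Y=\{H'\in X:H'\cap cL\neq\emptyset\}$ is nonempty, open
and closed, and $1_{Y}(1-c)p_{L}$ is a nonzero element of the crossed
product.

The covariant representation on $L^{2}(G/H)$ factors through
$C(X)\rtimes_{r}G$, because it is induced from the amenable group $H$. If
$gHg^{-1}\in Y$, then $c^{-1}gH\in LgH$, so every $L$-invariant function
takes the same value at $gH$ and at $c^{-1}gH$. Hence this representation
kills $1_{Y}(1-c)p_{L}$.
\end{proof}

\section{Traces and stability groups}\label{sec-trace}

\begin{thm}\label{thm-trace}
There is a unimodular \cs-simple group $G$ with the following properties.
\begin{enumerate}
\item $L(G)$ is not a factor. For some compact open subgroup $K$, the
algebra $p_{K}\csr(G)p_{K}$ has more than one tracial state.
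\item $G$ has an open normal subgroup $G^{0}$ which is not \cs-simple.
\item $G$ acts minimally on the Cantor set $X$, every stability group is
equal to $G^{0}$, and $C(X)\rtimes_{r}G$ is simple.
\end{enumerate}
\end{thm}

We first describe one step of the tower. Let $S$ be unimodular, let $U$ be
a compact open subgroup, and put $P=P(S,U)$. Let $W$ be a finite
$\FF$-vector space with two distinct nonzero vectors $w_{0}$ and $w_{1}$.
Put $D=S\times P$ and $E=S\times U\subset D$. For $w\in W\setminus\{0\}$,
define open embeddings $\iota_{w}:E\to D$ by
\[
\iota_{w_{1}}(s,u)=(u,s),\qquad\iota_{w}(s,u)=(s,u)\quad(w\ne w_{1}).
\]
Let
\[
Q=\langle\,D,\ t_{w}\ (w\neq0)\mid t_{w_{0}}=1,\
t_{w}et_{w}^{-1}=\iota_{w}(e)\ \ (e\in E)\,\rangle .
\]
Each $t_{w}$ normalizes the compact open subgroup $U\times U$, so $Q$ is
unimodular. It is the fundamental group of a graph of groups with two
vertex groups, $E$ and $D$, and one edge for each $w\ne0$. In the
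Bass--Serre tree, the neighbors of the vertex $qE$ are the distinct
vertices $qt_{w}^{-1}D$.

Let $N$ be the compact group of functions $\nu:Q/D\to\FF$ such that, for
every $q\in Q$, the function $w\mapsto\nu(qt_{w}^{-1}D)$ extends to a
linear functional on $W$. The group $Q$ acts on $N$ by translation. For
$y\in Q/D$, put $\chi_{y}(\nu)=(-1)^{\nu(y)}$, and write $\chi_{w}$ for the
character given by $y=t_{w}^{-1}D$. Let $N_{0}$ be the common kernel of the
$\chi_{w}$.

\begin{lemma}\label{lem-characters}
The characters $\chi_{y}$ are nontrivial and pairwise distinct. The
subgroup $N_{0}$ has index $|W|$ in $N$, and
$N_{0}^{\perp}=\{1\}\cup\{\chi_{w}:w\ne0\}$. The group $E$ fixes every
element of $N_{0}^{\perp}$.
\end{lemma}

\begin{proof}
Suppose that linear functionals are given at the $E$-vertices of a
subtree, and agree at common neighbors. Then they extend to an element of
$N$. Indeed, as we move outward, each new $E$-vertex has just one neighbor
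with a prescribed value. In particular $N/N_{0}$ is the dual space of $W$,
which gives the description of $N_{0}^{\perp}$. Two distinct nonzero
vectors over $\FF$ are linearly independent. So along the geodesic from
$y$ to $y'\ne y$ we may prescribe the value $1$ at $y'$ and $0$ at the
other $D$-vertices. Hence $\chi_{y'}$ is nontrivial and differs from
$\chi_{y}$. Finally, $E$ fixes each vertex $t_{w}^{-1}D$.
\end{proof}

Put $S'=N\rtimes Q$ and $F=N_{0}\rtimes(1\times U)$, and identify $S$ with
$S\times1$. Then $F\rtimes S=N_{0}\rtimes E$ is open in the unimodular
group $S'$.

\begin{remark}
The reduction of the transformation groupoid $\widehat N\rtimes Q$ to
$N_{0}^{\perp}$ is the disjoint union of $Q$ and a transitive groupoid
with stability group $D$. By the Equivalence Theorem \cite{SW}, the corner
$p_{N_{0}}\csr(S')p_{N_{0}}$ is Morita equivalent to
$\csr(Q)\oplus\csr(D)$. The group $E$ enters the second summand through
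the maps $\iota_{w}$. All but one of them preserve the center of $L(S)$,
and the remaining one forces simplicity.
\end{remark}

Suppose in addition that $\phi:S\to A$ is a continuous surjection onto a
finite group, with $\phi(U)=1$. Extend $\phi$ to $P$ by making it trivial
on $\Z$. Let $A'=(A\times A)\rtimes\Z/2$, where $\Z/2$ exchanges the
factors, and identify $A$ with $A\times1$. Define a surjection
$\phi':S'\to A'$ as follows. It is trivial on $N$ and equals
$\phi\times\phi$ on $D$. It sends $t_{w_{1}}$ to the generator of $\Z/2$,
and sends the other $t_{w}$ to $1$. Then $\phi'$ extends $\phi$ and is
trivial on $F$.

\begin{proof}[Proof of Theorem~\ref{thm-trace}]
Start with $S_{0}=\Z/2$ and $A_{0}=1$, and iterate the construction. At
stage $n$ use a space $W$ with $|W|=2^{2n+7}$, and choose the subgroups
$U_{n}\subset\ker\phi_{n}$ to be shrinking. Let $G$ be the limit. The
$\phi_{n}$ define a homomorphism from $G$ onto the discrete group
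$\bigcup_{n}A_{n}$. Let $G^{0}$ be its kernel. When $n$ is fixed, we use
the notation above for the step from $S=S_{n}$ to $S'=S_{n+1}$.

Choose maps $A_{n+1}\to A_{n}$ which are equivariant for left translation
by $A_{n}$, and let $X$ be the inverse limit. It is a Cantor set. The group
$A_{n}$ acts on $X$ by translating the coordinates of index at least $n$.
The resulting action of $\bigcup_{n}A_{n}$ is free and minimal. So $G$
acts minimally on $X$, and every stability group is $G^{0}$.

\smallskip
\emph{Simplicity.} We treat $C(X)\rtimes_{r}G$ and $\csr(G)$ together. For
the latter, replace $X$ and each $A_{m}$ by a point, and $\ker\phi_{m}$ by
$S_{m}$, in the next paragraph.

Let $(M,\pi)$ be a nonzero representation of $C(X)\rtimes_{r}G$, and
suppose that its kernel $I$ is nonzero. For $b\in A_{m}$, let
$\delta_{b}\in C(X)$ be the characteristic function of the corresponding
cylinder. The subalgebras $C(A_{m})\rtimes_{r}S_{m}$ increase and have
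dense union, so $I$ meets one of them nontrivially. Its compression by
$\delta_{b}$ is $\delta_{b}\csr(\ker\phi_{m})$, and $S_{m}$ permutes the
$\delta_{b}$ transitively. Hence $I$ contains an element
$\sum_{b\in A_{m}}\delta_{b}x_{b}$ in which every $x_{b}\in\csr(S_{m})$ is
positive and nonzero. Choose $n\ge m$ so large that
$\pi(p_{L_{n}})\ne0$ and $y_{b}:=p_{L_{n}}x_{b}p_{L_{n}}\ne0$ for all $b$.
Then $y_{b}\in p_{U}\csr(S)p_{U}$. As $L_{n}\subset G^{0}$, we have
\begin{equation}\label{eq-kill}
\sum_{b}M(\delta_{b})\pi(y_{b})=0 .
\end{equation}

Let $\rho=\pi^{K_{n+1}}$, and for $\chi\in\widehat N$ let $\rho_{\chi}$ be
the $\chi$-isotypic subspace. There is a nonzero vector in $\rho$ fixed by
$N_{0}\rtimes(U\times U)$. So for some $\chi\in N_{0}^{\perp}$, the space
$\rho_{\chi}$ contains a nonzero vector fixed by $U\times U$. Write
$t=t_{w_{1}}$. The element $t^{-1}t_{w}$ normalizes $U\times U$ and
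carries $\chi_{w}$ to $\chi_{w_{1}}$. So we may assume that $\chi=1$ or
$\chi=\chi_{w_{1}}$. In both cases $\chi$ is fixed by $t^{-1}Dt$.

Let $\mathcal K$ be the space of vectors in $\rho_{\chi}$ which are fixed
by $1\times U=t^{-1}(U\times1)t$. Then
$\mathcal K\subset\rho^{F}=\pi^{K_{n}}$. It is invariant under $M$,
because $N$, $1\times U$ and $K_{n+1}$ lie in $G^{0}$. It is also
invariant under the closed subgroup $t^{-1}(1\times P)t$. This subgroup is
a copy of $P$ in which the vertex group $S$ is
$t^{-1}(1\times S)t=S\times1$. So $\mathcal K$ carries a tempered
representation of $P$ which extends the given action of $S$ and has a
nonzero $U$-fixed vector.

The element $t^{-1}(1,\tau)t$ lies in $G^{0}$, so it commutes with $M$.
Restrict \eqref{eq-kill} to $\mathcal K$ and average over the powers of
this element. Lemma~\ref{lem-powers}(b) gives
\[
\sum_{b}\omega(y_{b})M(\delta_{b})\pi(p_{U})|_{\mathcal K}=0 .
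\]
Every $\omega(y_{b})$ is strictly positive, so
$\pi(p_{U})|_{\mathcal K}=0$. This is a contradiction. Thus $G$ is
\cs-simple, and (c) holds.

\smallskip
\emph{Proof of \textup{(a)}.} Let $z_{0}$ be a minimal projection of
$L(S_{0})$. Suppose that $z_{n}$ is a central projection of $L(S)$, and
regard it as an element of $L(S')$. It commutes with $D$. Let
$e_{\chi}\in L(S')$ be the spectral projection of $N$ at $\chi$, and put
\[
z_{n+1}=\sum_{qD\in Q/D}\lambda(q)\,z_{n}e_{\chi_{w_{0}}}\,\lambda(q)^{*}.
\]
The stabilizer of $\chi_{w_{0}}$ is $D$, so the summands are well-defined
orthogonal projections. They commute with $N$ and are permuted by $Q$.
Hence $z_{n+1}$ is a central projection of $L(S')$. For $w\neq w_{1}$ the
element $t_{w}$ commutes with $S$, and so
$z_{n+1}e_{\chi_{w}}=z_{n}e_{\chi_{w}}$.

A function $\xi\in L^{2}(S)\subset L^{2}(S')$ is $N_{0}$-invariant, and its
translates by the cosets in $N/N_{0}$ have disjoint supports. So
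$\|e_{\chi}\xi\|^{2}=\|\xi\|^{2}/|W|$ for each $\chi\in N_{0}^{\perp}$.
Only the characters $1$ and $\chi_{w_{1}}$ contribute to
$(z_{n+1}-z_{n})\xi$, and therefore
\[
\|(z_{n+1}-z_{n})\xi\|\le(2/|W|)^{1/2}\|\xi\|=2^{-n-3}\|\xi\|
\qquad(\xi\in L^{2}(S_{n})).
\]

Now regard $z_{n}$ as a projection in $p_{K_{n}}L(G_{n})\subset L(G)$. It
commutes with $G_{n}$. By the estimate, the $z_{n}$ converge strongly to a
central projection $z$ of $L(G)$. Let $\xi$ be the normalized
characteristic function of the compact open subgroup $K=K_{0}$. Then
$\|z_{0}\xi\|=2^{-1/2}$ and $\|(z-z_{0})\xi\|\le1/4$, so
$0<\|z\xi\|<1$. Hence $L(G)$ is not a factor. Since $G$ is unimodular,
$\xi$ is a trace vector for $p_{K}L(G)p_{K}$. The vectors $z\xi$ and
$(1-z)\xi$ therefore give two disjoint normal traces on this algebra.
After normalization they restrict to distinct tracial states on the weakly
dense subalgebra $p_{K}\csr(G)p_{K}$.

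\smallskip
\emph{Proof of \textup{(b)}.} A superscript $0$ will denote intersection
with $G^{0}$. The group $G^{0}$ is the limit of the tower
$(S_{n}^{0},F_{n})$, and $D^{0}=S^{0}\times P^{0}$. Let $\sigma_{0}$ be the
trivial representation of $S_{0}^{0}=\Z/2$, and define tempered
representations
\[
\sigma_{n+1}=\Ind_{N\rtimes D^{0}}^{N\rtimes Q^{0}}
\bigl(\chi_{w_{0}}\otimes(\sigma_{n}\times\lambda_{P^{0}})\bigr),
\]
where $\times$ denotes the outer tensor product. The characters of $N$
which occur in $\sigma_{n+1}$ form the $Q^{0}$-orbit of $\chi_{w_{0}}$. By
Lemma~\ref{lem-characters}, $\chi_{w}$ lies in this orbit exactly when
$\phi'(t_{w})\in\phi'(D)=A\times A$, that is, when $w\ne w_{1}$. In that
case $t_{w}$ belongs to $Q^{0}$ and commutes with $E$. So the
$N_{0}$-fixed space of $\sigma_{n+1}$ is the sum of $|W|-2$ copies of the
restriction of $\sigma_{n}\times\lambda_{P^{0}}$ to $S^{0}\times U$. Taking
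the vectors fixed by $1\times U$, we see that $\sigma_{n+1}^{F}$ is a
nonzero multiple of $\sigma_{n}$. By Lemma~\ref{lem-tower}(b),
$\csr(G^{0})$ has an ideal which meets $\csr(\Z/2)$ in $\ker\sigma_{0}$.
This ideal is nonzero and proper.
\end{proof}

\begin{remark}
The two minimal groupoids $X\rtimes G$ and $(G/G^{0})\rtimes G$ have the
same group $G^{0}$ as stability group at every unit. The first has a
simple reduced algebra. The second is equivalent to $G^{0}$, so by
\cite{SW} its reduced algebra is not simple. Thus the stability groups of
a minimal locally compact groupoid do not determine whether its reduced
algebra is simple.
\end{remark}

\appendix

\section{Powers's averaging argument}\label{sec-powers}

\begin{proof}[Proof of Lemma~\ref{lem-powers}]
(a) The group $U$ preserves $\T(u,x)$, and the sets
$\tau^{j}\T(u,x)=\T(u,\tau^{j}x)$ are disjoint. The complement of
$\T(u,x)$ is the branch at $x$ which contains $u$. An element of
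$P_{x}\setminus U$ carries it to another branch at $x$, and that branch
lies in $\T(u,x)$.

(b) Let $\omega$ be the vector state given by the normalized
characteristic function of $U$. The right translates of this function span
a dense subspace of $p_{U}L^{2}(P_{x})$, so $\omega$ is faithful on
$p_{U}\csr(P_{x})p_{U}$. It suffices to prove convergence when $y$ is a
$U$-biinvariant function in $C_{c}(P_{x})$. Then $y=\omega(y)p_{U}+y'$,
where $y'$ vanishes on $U$, and $\tau$ commutes with $p_{U}$.

Let $e$ be the projection of $L^{2}(P)$ onto $L^{2}(\Theta)$, and let
$T=\lambda(y')$. By (a) we have $(1-e)T(1-e)=0$, so $T=Te+eT(1-e)$. The
conjugates of $e$ by the powers of $\lambda(\tau)$ are pairwise orthogonal.
So the conjugates of $Te$ have orthogonal supports, and those of
$eT(1-e)$ have orthogonal ranges. Hence
\[
\Bigl\|\sum_{j=1}^{k}\lambda(\tau)^{j}T\lambda(\tau)^{-j}\Bigr\|
\le2\sqrt k\,\|T\|,
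\]
and the assertion follows on dividing by $k$.
\end{proof}

\end{document}
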